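# Irreducibility in the $p$-adic Jacquet–Langlands correspondence without genericity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge5$, let $D$ be the quaternion division algebra over $\mathbb Q_p$, and let $\mathrm{JL}(\rho)$ be the Banach representation of $D^\times$ that Scholze's functor attaches to an absolutely irreducible two-dimensional representation $\rho$ of $\mathrm{Gal}_{\mathbb Q_p}$. We prove that $\mathrm{JL}(\rho)^{\rm an}$ is absolutely irreducible modulo its largest finite-dimensional subrepresentation, with no hypothesis on $\bar\rho$. We also show that this quotient is semisimple of length at most four on every open subgroup. The main step is a multiplicity formula for Scholze's functor on all mod $p$ representations of finite length with a central character.

## 1. Introduction

Throughout, $p\ge5$, $G=\mathrm{GL}_2(\mathbb Q_p)$ and $C=\mathbb C_p$. The coefficient field $E$ is a finite extension of $\mathbb Q_{p^2}$, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. Put $D^1=\ker(\mathrm{Nrd})$ and $U=D^1\cap(1+\varpi_D\mathcal O_D)$.

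Scholze [Sch] attaches to a smooth $p$-power torsion representation $\pi$ of $G$ the representations $\mathcal S^i(\pi)=H^i_{\text{ét}}(\mathbb P^1_C,\mathcal F_\pi)$ of $D^\times$. Write $\check{\mathcal S}^i$ for the resulting functors on admissible unitary Banach representations.

Let $\rho:\mathrm{Gal}_{\mathbb Q_p}\to\mathrm{GL}_2(E)$ be absolutely irreducible, and let $\Pi(\rho)$ be the corresponding Banach representation of $G$. Liu and Wang [LW, Cor. 1.4, Thm. 1.5] prove that
$$\check{\mathcal S}^1(\Pi(\rho))\cong\rho(-1)\otimes \mathrm{JL}(\rho),\tag{1}$$
where the twist depends on normalizations. They also prove that the space $\mathrm{JL}(\rho)^{1\text{-alg}}$ of $D^1$-locally algebraic vectors is finite-dimensional. This space is the sum of all finite-dimensional subrepresentations. Put
$$\mathcal T(\rho)=\mathrm{JL}(\rho)/\mathrm{JL}(\rho)^{1\text{-alg}}.$$

### Previous results

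Dospinescu, Paškūnas and Schraen [DPS] proved that $\mathrm{JL}(\rho)$ has finite length when the difference of the Sen weights is not a nonzero integer, and they raised the question of irreducibility. For generic $\bar\rho$, Hu and Wang [HW1, HW2] computed the mod $p$ multiplicity, and proved irreducibility of the Banach quotient when $\rho$ has global origin. Ding [Di] proved that $\mathrm{JL}(\rho)^{\rm an}$ always has finite length.

The strongest irreducibility theorem I know is due to Xiao [X]: $\mathcal T(\rho)^{\rm an}$ is topologically irreducible if $\bar\rho$ is generic. Up to twist, this excludes
$$\bar\rho^{\rm ss}\cong\mathrm{Ind}\,\omega_2,\qquad \mathrm{Ind}\,\omega_2^2,\qquad 1\oplus(\text{unramified}),\qquad 1\oplus\omega .$$
The first three cases are also excluded from the theorem [LW, Thm. 1.1] that $\mathrm{JL}(\rho)$ is infinite-dimensional.

### New results

**Theorem A.** *For every absolutely irreducible $\rho$, the representation $\mathcal T(\rho)^{\rm an}$ is infinite-dimensional and absolutely topologically irreducible. The same holds for $\mathcal T(\rho)$.*

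The next theorem strengthens the conclusion, also for generic $\bar\rho$.

**Theorem B.** *After a finite extension of $E$, we have $\mathcal T(\rho)^{\rm an}|_U=V_1\oplus\dots\oplus V_\ell$ with $\ell\in\{1,2,4\}$, and each $V_i$ is absolutely topologically irreducible under every open subgroup of $U$. Moreover $\ell=1$ if and only if $\mathcal T(\rho)^{\rm an}\not\cong\mathcal T(\rho)^{\rm an}\otimes(\eta\circ\mathrm{Nrd})$ for each of the three nontrivial quadratic characters $\eta$ of $\mathbb Q_p^\times$.*

Both theorems rest on a multiplicity formula. Let $d(\pi)$ be the dimension of the image of $\pi$ under Colmez's functor. It is additive, and equals $0,1,1,2$ on characters, twists of Steinberg, principal series and supersingular representations respectively. Call $T=\gamma^{\mathbb Z_p}$ a *ramified line* if $\gamma\in U$ and $\gamma\not\equiv1\pmod p$.

**Theorem C.** *Let $\pi$ be a smooth $k$-representation of $G$ of finite length with a central character, and let $T$ be a ramified line. Then $\mathcal S^0(\pi)$ and $\mathcal S^2(\pi)$ are finite-dimensional, and $\mathcal S^1(\pi)^\vee$ is a finitely generated $k[[T]]$-module of rank $4d(\pi)$. If $\pi$ is supersingular, then $\mathcal S^2(\pi)=0$.*

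In the generic cases this recovers results of Hu and Wang by a different method.

**Corollary D.** *Let $\Pi$ be an admissible unitary Banach representation of $G$ of finite length with a central character, and let $\Theta\subset\Pi$ be an open bounded invariant lattice. After a finite extension of $E$, the representation $\check{\mathcal S}^1(\Pi)^{\rm an}$ has exactly $d(\Theta/\varpi)$ infinite-dimensional Jordan–Hölder factors.*

As in [X], the primes $2$ and $3$ are not treated.

### Method

We use Xiao's irreducibility criterion. The work lies in verifying its hypotheses for all $\rho$.

For principal series, we identify the $T$-invariants of $\mathcal S^1$, up to a bounded error, with a Galois cohomology group. The rank $4$ then comes from Tate's Euler characteristic formula (§3).

A supersingular representation is the special fibre of a family over $k[[\lambda]]$ whose generic fibre has no supersingular constituent (§6). Two results allow us to compare the fibres. One is a version in families of Sorgdrager's Casimir argument [So] (§4). The other is a finiteness theorem with noetherian coefficients (§5), which combines Scholze's shrinking-cover argument with the use of nearby cycles by Colmez, Dospinescu and Nizioł [CDN]. Ramified tori are also used in [Zh], to study Gelfand–Kirillov dimension.

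## 2. Notation and quoted results

### The group $U$

Choose $\varpi_D$ with $\varpi_D^2=p$, and a unit $\vartheta\in\mathbb Z_{p^2}$ that anticommutes with it. Then $a=\vartheta^2$ is a nonsquare in $\mathbb Z_p^\times$. Put
$$X_1=\varpi_D,\qquad X_2=\varpi_D\vartheta,\qquad X_3=p\vartheta,\qquad \Omega=X_3^2+paX_1^2-pX_2^2 .$$
Here $\Omega$ is the Casimir element of the enveloping algebra.

The $\exp X_i$ form an ordered basis of the $p$-valued group $U$. Give $b_i=\exp X_i-1$ the degrees $\frac12,\frac12,1$, and let $|\alpha|$ be the degree of the ordered monomial $b^\alpha$. On $k[[U]]$ we have $\mathrm{Fil}^{j/2}=\mathfrak m^j$, where $\mathfrak m$ is the augmentation ideal. The graded ring $S$ is the enveloping algebra of a Heisenberg Lie algebra whose basis is given by the symbols $x_1,x_2,x_3$ of the $b_i$, with $x_3$ central [X, §§3.1, 3.5]. Put $q=\bar ax_1^2-x_2^2$ and $J=(x_3,q)$.

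For a ramified line $T=\gamma^{\mathbb Z_p}$, put $t=\gamma-1$ and $T_n=T^{p^n}$. The symbol $\bar t$ is a nonzero $\mathbb F_p$-linear combination of $x_1$ and $x_2$. Since $q$ is anisotropic over $\mathbb F_p$, a finite $S$-module killed by a power of $J$ is finite over $k[\bar t]$.

If $X$ is a smooth representation with $X^\vee$ finite over $k[[T]]$, write $\mathrm{rk}_TX$ for the rank of $X^\vee$. Then $\dim X^{T_n}=p^n\,\mathrm{rk}_TX+O(1)$. If $X$ is a representation of $U$, its Gelfand–Kirillov dimension is at most one.

### Quoted results

Write $G_0=\mathrm{GL}_2(\mathbb Z_p)$ and $\mathrm{SL}_2=\mathrm{SL}_2(\mathbb Q_p)$. Let $I_1$ be the pro-$p$ Iwahori subgroup and $B$ the Borel subgroup.

**(Q1) Scholze's functor** ([Sch]; see also [LW, §3]). The $\mathcal S^i$ commute with filtered colimits and preserve admissibility and central characters. Torsion étale sheaves on $\mathbb P^1_C$ have no cohomology above degree $2$. As a module, $\mathcal S^0(V)=V^{\mathrm{SL}_2}$. Twisting $V$ by a character does not change $\mathcal S^i(V)|_{D^1}$. For admissible $V$ over $k$, the map
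$$\mathcal S^i(V)\otimes\mathcal O_C/p\to H^i(\mathbb P^1_C,\mathcal F_V\otimes\mathcal O^+/p)$$
is an almost isomorphism.

**(Q2) Mod $p$ representations** ([BL], [Br]). Over an algebraically closed field of characteristic $p$, the irreducible admissible representations of $G$ are of the four types listed before Theorem C. For $1\le r\le p-1$ put
$$\tilde P=\text{c-Ind}_{G_0p^{\mathbb Z}}^G\mathrm{Sym}^r\mathcal O^2,\qquad P=\tilde P/\varpi,$$
with $p$ acting trivially, and let $\lambda$ be the standard Hecke operator. It is injective on $P$. The quotient $P/\lambda$ is admissible, absolutely irreducible and supersingular, and every supersingular representation is a twist of one of these.

Call a representation
$$\mathcal I=\mathrm{Ind}_B^G\big(\omega^i\mathrm{nr}(y)\otimes\omega^{i'}\mathrm{nr}(y)^{-1}\big)$$
over $k[y^{\pm1}]$ a *universal principal series*, and write $\mathcal I(y_0)$ for its specializations. By [BL, Thm. 25], $P[1/\lambda]$ is a universal principal series with $y=\lambda^{\pm1}$.

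**(Q3) Results of Paškūnas.**

(a) As a representation of $I_1$, a supersingular representation is the quotient of a direct sum of four representations by a finite-dimensional subspace. Each summand is isomorphic to $C^\infty(\mathbb Z_p,k)$ under the upper or the lower unipotent subgroup of $I_1$ [P1, §§4, 6].

(b) For $E$ large, the reduction of $\Pi(\rho)$ is either irreducible supersingular, or has the same constituents as $\mathrm{Ind}(\chi_1\otimes\chi_2\omega^{-1})\oplus\mathrm{Ind}(\chi_2\otimes\chi_1\omega^{-1})$ [P2, Thm. 1.1].

**(Q4) Duality.** Let $\mathbb D^i$ be Kohlhaase's higher smooth duals of an admissible representation [Ko].

- $\mathbb D^0X$ is the dual of the largest finite-dimensional quotient of $X$.
- If $X\neq0$ has Gelfand–Kirillov dimension $\delta$, then $\mathbb D^iX=0$ for $i>\delta$, and $\mathbb D^\delta X$ is nonzero of Gelfand–Kirillov dimension $\delta$.
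- For principal series and supersingular representations only $\mathbb D^1$ is nonzero. It preserves supersingularity, and sends $\mathrm{Ind}(\chi_1\otimes\chi_2\omega^{-1})$ to $\mathrm{Ind}(\chi_1^{-1}\omega\otimes\chi_2^{-1})$.

Hansen and Mann [HM, Thm. 1.2] prove that $\mathbb D\circ R\mathcal S\cong R\mathcal S\circ\mathbb D[2](1)$ on admissible representations.

**(Q5) Infinitesimal characters** ([DPS, Thm. 1.1]). If $\Pi$ is admissible, unitary, absolutely irreducible and non-ordinary, then $\Pi^{\rm an}$ and $\check{\mathcal S}^1(\Pi)^{\rm an}$ have the same infinitesimal character.

**(Q6) Xiao's criterion.** Call an admissible unitary Banach representation $X$ of $D^\times$ *quasi-simple* if it has a central character and $X^{\rm an}$ has an infinitesimal character. Let $\bar M$ be the reduction of an invariant lattice in $X'$. Then
$$\dim\bar M/\mathfrak m^j\bar M=\mu(X)\,j+O(1)$$
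for an additive invariant $\mu$. For quasi-simple $X$:

(a) If $X$ is infinite-dimensional, then $\mu(X)\ge4$ [X, Lem. 2.5, Cor. 3.6, Thm. 3.15, Prop. 4.1]. This builds on [HW2] and [So].

(b) If $\mu(X)=4$ and $X$ has no nonzero finite-dimensional subrepresentation or quotient, then $X^{\rm an}$ is topologically irreducible [X, Cor. 4.3].

In (b), the condition on quotients is Xiao's purity hypothesis, because $X$ has Gelfand–Kirillov dimension one.

We will use (Q4) through the following lemma.

**Lemma 2.1.** *Let $V$ be a smooth $k$-representation of $G$ of finite length, with a central character and no nonzero finite-dimensional quotient. Suppose all $\mathcal S^j(V)$ have Gelfand–Kirillov dimension at most one. Then $\mathcal S^2(V)=0$ and*
$$\dim\mathbb D^0\mathcal S^1(V)\le\dim(\mathbb D^1V)^{\mathrm{SL}_2}.$$

*Proof.* Only $\mathbb D^1V$ is nonzero, so (Q4) gives a spectral sequence
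$$\mathbb D^i\mathcal S^j(V)\Rightarrow\mathcal S^{i-j+1}(\mathbb D^1V).$$
It degenerates, since only $i=0,1$ occur. Hence $\mathbb D^0\mathcal S^2(V)=0$. Also $\mathbb D^1\mathcal S^2(V)$ and $\mathbb D^0\mathcal S^1(V)$ are subquotients of the finite-dimensional space $(\mathbb D^1V)^{\mathrm{SL}_2}$. This gives the inequality, and shows that $\mathcal S^2(V)$ cannot have Gelfand–Kirillov dimension one. So $\mathcal S^2(V)$ is finite-dimensional with zero dual, and it vanishes. ∎

## 3. Principal series

Let $\mathcal M_\infty\to\mathbb P^1_C$ be the Lubin–Tate $G$-torsor, and put $Y=\mathcal M_\infty/B$. Ludwig [Lu] proved that $Y$ is a quasicompact quasiseparated perfectoid space whose underlying spectral space has dimension one. The map $f:Y\to\mathbb P^1_C$ is pro-étale locally a product with the profinite set $G/B$. So if $\mathbb L_W$ is the sheaf on $Y$ attached to a smooth $B$-representation $W$, then $Rf_*\mathbb L_W=\mathcal F_{\mathrm{Ind}\,W}$. The same holds after tensoring with $\mathcal O^+/p$.

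We recall Hansen's description of $Y$ [JL, Appendix]. By [SW], $\mathcal M_\infty$ parametrizes pairs $(s_1,s_2)$ of sections of $\mathcal O(1/2)$ on the Fargues–Fontaine curve such that $s_1\wedge s_2$ has divisor $\infty$. Let $Z$ be the space of fibrewise nonzero sections of $\mathcal O(1/2)$. It is the punctured universal cover of the height two formal group, a punctured perfectoid disc over $C^\flat$.

A point $s_1$ of $Z$ gives an exact sequence $0\to\mathcal O\to\mathcal O(1/2)\to\mathcal O(1)\to0$. Hence the choices of $s_2$ form a pro-étale torsor under the mirabolic subgroup. Thus $Y=Z/\mathbb Q_p^\times$, equivariantly for $D^\times$.

**Proposition 3.1.** *Let $\pi=\mathrm{Ind}_B^G\chi$, where $\chi$ is any smooth character over a finite field. Then $\mathcal S^1(\pi)^\vee$ is finite of rank $4$ over the Iwasawa algebra of $T$.*

*Proof.* The field $L_T=\mathbb Q_p(\gamma)\subset D$ is a ramified quadratic extension of $\mathbb Q_p$. Its group of principal units is $(1+p\mathbb Z_p)\times T$. So $\mathbb Q_p^\times T_n$ has index $2p^n$ in $L_T^\times$.

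With its action of $\mathcal O_{L_T}$, the height two formal group over $\bar{\mathbb F}_p$ is the Lubin–Tate module of $L_T$. The group $L_T^\times$ acts freely on $Z$, and Weinstein's theorem [We] says that $\pi_1(Z/L_T^\times)=\mathrm{Gal}_{L_T}$. Since $Z$ is connected, $Y/T_n=Z/\mathbb Q_p^\times T_n$ is a connected finite étale cover of degree $2p^n$. Hence
$$\pi_1(Y/T_n)=\mathrm{Gal}_{L_n}\quad\text{with}\quad[L_n:\mathbb Q_p]=4p^n .$$

The equivariant rank one local system $\mathbb L_\chi$ descends to a character $\psi_n$ of this group. First cohomology of a local system classifies torsors, so
$$H^1(Y/T_n,\mathbb L_\chi)=H^1(\mathrm{Gal}_{L_n},\psi_n).$$
By Tate's formula, its dimension lies between $4p^n$ and $4p^n+2$. As $T_n$ has cohomological dimension one, there is an exact sequence
$$0\to H^1(T_n,\mathcal S^0\pi)\to H^1(Y/T_n,\mathbb L_\chi)\to\mathcal S^1(\pi)^{T_n}\to0 .$$
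The first term has dimension at most one. So $\dim\mathcal S^1(\pi)^{T_n}=4p^n+O(1)$, and topological Nakayama finishes the proof. ∎

We also need a small extension of Ludwig's vanishing theorem, with the same proof.

**Lemma 3.2.** *If $V$ is a locally admissible quotient of a universal principal series $\mathcal I$, then $\mathcal S^2(V)=0$.*

*Proof.* Write $\mathcal I=\mathrm{Ind}\,W$. The sheaf $\mathbb L_W$ comes from the $\mathbb Q_p^\times$-torsor $Z\to Y$. The map $Z/\mathbb Z_p^\times\to Y$ is a local isomorphism, because $p$ rescales the logarithmic radius. So locally on $|Y|$, the sheaf $\mathbb L_W$ is a direct sum of étale local systems of finite rank.

By almost purity, $\mathbb L_W\otimes\mathcal O^+/p$ is almost acyclic on small affinoid perfectoid opens. Since $|Y|$ is spectral of dimension one, $H^2(\mathbb P^1_C,\mathcal F_{\mathcal I}\otimes\mathcal O^+/p)$ is almost zero. As $H^2$ is right exact, the same holds with $V$ in place of $\mathcal I$. Now apply the comparison in (Q1), which passes to filtered colimits. ∎

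## 4. The Casimir operator in a family

Put $R=\mathcal O[[\lambda]]$ and $\Lambda=R[[U]]$. A bar denotes reduction modulo $\varpi$. The ideal $\mathfrak m$ is still the augmentation ideal of $U$; it does not contain $\lambda$.

**Proposition 4.1.** *Let $M$ be a finitely generated $\varpi$-torsion-free $\Lambda$-module, and let $c\in E$. Suppose that for every finite extension $E'/E$ and every $\xi\in E'$ with $|\xi|<1$, the element $\Omega-c$ kills*
$$D(U,E')\otimes_{E'[[U]]}(M\otimes_{R,\lambda\mapsto\xi}E').$$
*Then $(\mathrm{gr}_{\mathfrak m}\bar M)/\lambda$ is killed by a power of $J$. For every ramified line $T$,*
$$\mathfrak m^{j+1}\bar M=t\,\mathfrak m^j\bar M\qquad\text{for all large }j.\tag{2}$$

*Proof.* For rational numbers $\nu>1$ and $w>0$, define
$$\deg\Big(\sum c_{i,\alpha}\lambda^ib^\alpha\Big)=\min\big(\nu\, v_p(c_{i,\alpha})+iw+|\alpha|\big).$$
Then $\mathrm{gr}\,\Lambda=S[\lambda,\epsilon]$, where $\epsilon$ is the symbol of $\varpi$ ([ST, §4], [X, Lem. 2.2]). Let $\mathcal B$ be the completion of $\Lambda[1/p]$. It is a noetherian Banach algebra containing $D(U,E)$. Put $N=\mathcal B\otimes_\Lambda M$.

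*Step 1: the graded module of $N$.* Write $M=\Lambda^s/\mathcal R$. Since $M$ is torsion-free, $\bar{\mathcal R}\subset\bar\Lambda^s$. Give the monomial $\lambda^ib^\alpha e_l$ the bidegree $(|\alpha|,i)$, and order bidegrees lexicographically. For $0\ne v\in\bar\Lambda^s$, let $\mathrm{in}(v)\in S[\lambda]^s$ be its part of least bidegree. The initial forms of elements of $\bar{\mathcal R}$ span a bigraded submodule $\mathrm{In}$. Put $\mathcal G=S[\lambda]^s/\mathrm{In}$. By construction,
$$\mathcal G/\lambda=(\mathrm{gr}_{\mathfrak m}\bar M)/\lambda.$$

Choose finitely many $v_j\in\mathcal R$ such that the $\mathrm{in}(\bar v_j)$ generate $\mathrm{In}$, and let $(d_j,l_j)$ be their bidegrees. Fix $w$ with $wl_j<\frac12$ for all $j$. If $\nu$ is so large that $\deg\varpi>d_j+\frac12$ for all $j$, then the principal symbol of $v_j$ is $\mathrm{in}(\bar v_j)$. This last property persists under finite extensions of $E$. We claim it implies
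$$\mathrm{gr}\,N=\mathcal G[\epsilon^{\pm1}].\tag{3}$$

Choose a set $\mathcal W$ of monomials that gives a $k$-basis of $\mathcal G$. By successive approximation, any $v\in\mathcal R$ can be written as $v=\sum f_jv_j+v'$, where $f_j\in\Lambda$, $\deg(f_jv_j)\ge\deg v$, and $v'$ involves only monomials in $\mathcal W$. Then $v'\in\mathcal R$.

If $v'\ne0$, divide it by the largest possible power of $\varpi$. The result is still in $\mathcal R$. The initial form of its reduction is then a nonzero element of $\mathrm{In}$ in the span of $\mathcal W$, which is impossible. So $v'=0$ and $\mathrm{gr}\,\mathcal R=\mathrm{In}[\epsilon]$. Inverting $p$ and completing gives (3).

*Step 2: the symbol of $\Omega-c$* (following [So]). Take $\nu=p^m\pm1$ with $m$ large. In the series $X_i=\log(1+b_i)$, the unique term of least degree is $p^{-m}b_i^{p^m}$. This is because
$$(p-1)p^{m-1}\deg b_i<\nu<(p-1)p^m\deg b_i.$$
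Therefore
$$\deg X_3^2=2p^m-2m\nu,\qquad \deg(pX_1^2)=\deg(pX_2^2)=p^m+\nu-2m\nu .$$
For large $m$, both are smaller than $\deg c$. So, up to a unit of $k[\epsilon^{\pm1}]$, the symbol of $\Omega-c$ is
$$x_3^{2p^m}\ \text{ if }\nu=p^m+1,\qquad \bar ax_1^{2p^m}-x_2^{2p^m}\ \text{ if }\nu=p^m-1.\tag{4}$$

*Step 3: both elements in (4) act nilpotently on $\mathcal G$.* Fix one of the two values of $\nu$. Enlarge $E$ so that all degrees lie in $\deg(E^\times)$. Let $\mathcal B^\circ$ and $N^\circ$ be the parts of degree at least $0$. Then $\mathcal B^\circ/\varpi=S[\lambda]$, and $N^\circ/\varpi=\mathcal G$ by (3). Rescale $\Omega-c$ to a central element $z\in\mathcal B^\circ$ of degree $0$.

Rescale $\lambda,X_1,X_2,X_3$ to degree $0$ as well, and let $\mathfrak L$ be their $\mathcal O$-span. Their reductions are nonzero multiples of $\lambda,x_1^{p^m},x_2^{p^m},x_3^{p^m}$. These are linearly independent and central in $S[\lambda]$, so $[\mathfrak L,\mathfrak L]\subset\varpi\mathfrak L$. The ring $S[\lambda]$ is finite over the subalgebra they generate. So $\mathcal B^\circ$ is finite over the $\varpi$-adically completed enveloping algebra $\widehat{\mathcal U}(\mathfrak L)$.

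Suppose $\bar z$ is not nilpotent on $\mathcal G$. Let $u$ be a central variable. Then $u\bar z-1$ is injective on $\mathcal G[u]$, with nonzero cokernel. Hence $N^\circ\langle u\rangle/(uz-1)$ is nonzero and $\varpi$-torsion-free. So
$$N_1=\big(N^\circ\langle u\rangle/(uz-1)\big)[1/p]$$
is a nonzero finitely generated module over $\mathcal A=\widehat{\mathcal U}(\mathfrak L\oplus\mathcal Ou)[1/p]$.

The algebra $\mathcal A$ is almost commutative affinoid, and its slice is a commutative polynomial ring. For such algebras, Quillen's lemma [AW, Thm. D] says that endomorphisms of simple modules are algebraic over $E$. Apply this to the action of $\lambda$ on a simple quotient of $N_1$. We get a monic irreducible $h\in E[\lambda]$ with $N_1/hN_1\neq0$. The roots of $h$ have absolute value less than $1$, since $\lambda$ is topologically nilpotent.

Now use the hypothesis with $E'=E[\lambda]/h$. It shows that $z$ kills the image of $M$ in $N/hN$. Since $z$ is central, it kills $N_1/hN_1$. But $z$ is invertible on $N_1$, which is a contradiction.

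*Step 4: conclusion.* Modulo $x_3$, the second element in (4) is $q^{p^m}$. So a power of $J$ kills $\mathcal G/\lambda$, which is therefore finite over $k[\bar t]$. Each $\mathrm{gr}^j_{\mathfrak m}\bar M$ is finite over $k[[\lambda]]$. By Nakayama's lemma, $\bar t:\mathrm{gr}^j_{\mathfrak m}\bar M\to\mathrm{gr}^{j+1}_{\mathfrak m}\bar M$ is surjective for large $j$. Completeness gives (2). ∎

Apply this to a lattice $M$ in the dual of a quasi-simple representation $X$, with $\lambda$ acting by zero. Then (2) gives
$$\mu(X)=\mathrm{rank}_{k[[T]]}\bar M.\tag{5}$$

## 5. Finiteness with noetherian coefficients

Let $G'=G/p^{\mathbb Z}$, and let $K\subset1+\varpi_D\mathcal O_D$ be an open subgroup. By the isomorphism between the two towers [SW], $\mathcal M_\infty/Kp^{\mathbb Z}$ is a finite étale cover of Drinfeld's half-plane. It has a $G'$-equivariant model $\Sigma$ over a finite extension of $\mathbb Q_p$ ([RZ, Ch. 3], [CDN]).

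For an extension $L$ of this field, let $\mathcal X_L$ be the v-stack $[\Sigma_L/G']$. Then
$$\mathcal X_C=[\mathcal M_\infty/(G\times K)]=[\mathbb P^1_C/K].$$
A smooth representation $V$ of $G'$ defines an étale sheaf on $\mathcal X_L$. For $L$ finite over $\mathbb Q_p$ there are Cartan–Leray spectral sequences
$$H^i(K,\mathcal S^jV)\Rightarrow H^{i+j}(\mathcal X_C,V),\qquad H^i(\mathrm{Gal}_L,H^j(\mathcal X_C,V))\Rightarrow H^{i+j}(\mathcal X_L,V).\tag{6}$$
All coefficient modules here are discrete, because $\mathbb P^1_C$ is quasicompact and quasiseparated. So $H^i(\mathcal X_L,-)$ commutes with filtered colimits, and hence with flat change of coefficients.

Let $V$ be admissible over a finite field. Then the $H^j(\mathcal X_C,V)$ are finite. In the second spectral sequence, the column $i=1$ survives. Tate's formula therefore gives
$$0\le\dim H^{j+1}(\mathcal X_L,V)-[L:\mathbb Q_p]\dim H^j(\mathcal X_C,V)\le c(K,V),\tag{7}$$
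where $c(K,V)$ does not depend on $L$.

From now on, $L$ denotes a finite extension of $\mathbb Q_p$ that contains a fixed sufficiently large field, depending on $K$.

Call an inverse system $(M_n)$ of modules over a noetherian ring *small* if, for each $n$, the image of $M_{n'}\to M_n$ is finitely generated for some $n'\ge n$. Small systems are stable under subobjects, quotients and extensions.

**Lemma 5.1** (compare [CDN]). *Let $W_1\subset W_2\subset\cdots$ be quasicompact opens exhausting $\Sigma_L$. Then the system $(H^j(W_n,\mathbb F_p))_n$ is small.*

*Proof.* Any two such exhaustions are cofinal, so it suffices to treat one.

Take a cocompact Schottky group $\Gamma\subset G'$. Then $\Gamma\backslash\Sigma_L$ is a smooth projective curve, finite over a Mumford curve. For $L$ large, it has a strictly semistable model dominating the standard model of the Mumford curve. Pulling back gives a strictly semistable formal model of $\Sigma_L$. Its special fibre is a locally finite union of proper curves over a finite field. Exhaust the special fibre by quasicompact opens $Y_n$ with $\overline{Y_n}\subset Y_{n+1}$, and let $W_n$ be the tube of $Y_n$.

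For a coherent sheaf $\mathcal E$, the map $H^i(Y_{n+1},\mathcal E)\to H^i(Y_n,\mathcal E)$ factors through the finite group $H^i(\overline{Y_n},\mathcal E|_{\overline{Y_n}})$. So this system is small.

We may assume $\mu_p\subset L$. By Bloch–Kato and Hyodo [BK, Hy], each sheaf of nearby cycles $R^j\Psi\mathbb F_p$ has a finite filtration. As an abelian étale sheaf, each graded piece is either coherent (through Frobenius) or a sheaf of logarithmic forms. A sheaf of logarithmic forms is the kernel of an additive surjection between two coherent sheaves, namely one minus the inverse Cartier operator.

So the systems $(H^i(Y_n,R^j\Psi\mathbb F_p))_n$ are small. The nearby cycles spectral sequence finishes the proof. ∎

Let $A$ be a noetherian $k$-algebra, with the discrete topology. Call a smooth $A[G']$-module *cofinite* if its restriction to $G_0$ has a right resolution by finite direct sums of copies of $C^\infty(G_0,A)$. The same then holds for every open subgroup of a conjugate of $G_0$.

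**Proposition 5.2.** *If $V$ is cofinite, then every $H^j(\mathcal X_L,V)$ is finitely generated over $A$.*

*Proof.* For a vertex $v$ of the Bruhat–Tits tree and $n\geq1$, let $W_n(v)\subset\Sigma_L$ be the affinoid lying over the closed ball of radius $n$ around $v$. For a tuple $\mathbf v=(v_0,\dots,v_i)$ put $W_n(\mathbf v)=\bigcap_l W_n(v_l)$. The stabilizer $H_{\mathbf v}$ of $\mathbf v$ is open in a conjugate of $G_0$.

For each $n$, the $W_n(v)$ form a $G'$-stable open cover. Its Čech spectral sequence is
$$E_1^{i,j}(n)=\prod_{\mathbf v\bmod G'}H^j([W_n(\mathbf v)/H_{\mathbf v}],V)\ \Rightarrow\ H^{i+j}(\mathcal X_L,V).$$
These form an inverse system in $n$ with constant abutment.

Fix $\mathbf v$. By Shapiro's lemma,
$$H^j([W_n(\mathbf v)/H_{\mathbf v}],C^\infty(H_{\mathbf v},A))=H^j(W_n(\mathbf v),\mathbb F_p)\otimes A.$$
This system is small by Lemma 5.1. Resolving $V$ shows that $(H^j([W_n(\mathbf v)/H_{\mathbf v}],V))_n$ is small.

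For fixed $n$ and $i$, only finitely many orbits of tuples have $W_n(\mathbf v)\ne\emptyset$. So $(E_1^{i,j}(n))_n$ is small, and therefore so is the abutment. A small constant system is finitely generated. ∎

A universal principal series is cofinite, since $\mathcal I|_{G_0}=\mathcal I(1)|_{G_0}\otimes_kk[y^{\pm1}]$. It is also torsion-free over $k[y^{\pm1}]$. So for every closed point $y_0$,
$$\mathrm{rank}\,H^j(\mathcal X_L,\mathcal I)\le\dim_{k(y_0)}H^j(\mathcal X_L,\mathcal I(y_0)),\tag{8}$$
with equality for all but finitely many $y_0$.

**Corollary 5.3.** *Let $V$ be an irreducible admissible non-supersingular representation of $G'$ over an algebraically closed field containing $k$. There is a representation $V^{\rm sp}$ over a finite field, independent of $K$ and $L$, such that*
$$\dim H^j(\mathcal X_L,V)\le\dim H^j(\mathcal X_L,V^{\rm sp})\quad\text{for all }j.$$
*It satisfies $\dim\mathcal S^0(V^{\rm sp})\le1$. Moreover $\mathrm{rk}_T\mathcal S^1(V^{\rm sp})$ is $0$ if $V$ is a character, and $4$ otherwise.*

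*Proof.* If $V$ has a model over a finite field, take that model. Otherwise $V=\mathcal I(y_0)$ with $y_0$ transcendental. Then take $V^{\rm sp}=\mathcal I(1)$ and use (8). The ranks follow from Proposition 3.1, since all $\mathcal S^j$ of a character are finite-dimensional. ∎

## 6. Supersingular representations

Fix $1\le r\le p-1$ and use the notation of (Q2). Put
$$\pi=P/\lambda,\qquad\pi_j=P/\lambda^j,\qquad\pi_\infty=P[1/\lambda]/P.$$
Let $A=k[[\lambda]]$, and let $F$ be an algebraic closure of $k((\lambda))$.

### The family on the quaternionic side

**Lemma 6.1.**

*(a) We have $\mathcal S^2(\pi)=0$, and $\mathcal S^1(\pi)$ has no nonzero finite-dimensional quotient. The module $\mathcal S^1(\pi)^\vee$ is finite over $k[[T]]$. Call its rank $\mu_0$.*

*(b) For each $n$ there is an open subgroup $K\subset1+\varpi_D\mathcal O_D$ containing $T_n$ such that $\dim\mathcal S^1(\pi_j)^K\ge j\,p^n\mu_0$ for all $j$.*

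*Proof.* The sequence $\varpi,\lambda$ is regular on $\tilde P$. So $\tilde P\otimes_{\mathcal O[\lambda]}-$ is exact on discrete $R$-modules. Since $\mathcal S^0(\pi)=0$, the functor $\Phi=\mathcal S^1(\tilde P\otimes_{\mathcal O[\lambda]}-)$ is left exact on these modules. Put $M=\Phi(R^\vee)^\vee$. Left exactness gives
$$M\otimes_RQ=\Phi(Q^\vee)^\vee\quad\text{for every finite $R$-module }Q.$$
In particular $\bar M=\mathcal S^1(\pi_\infty)^\vee$ and $\bar M/\lambda^j=\mathcal S^1(\pi_j)^\vee$. By admissibility and Nakayama's lemma, $M$ is finite over $\Lambda$.

By (Q2) and Lemma 3.2, $\mathcal S^2(\pi_\infty)=0$. The long exact sequences then show that $M$ is $\varpi$-torsion-free and that $\bar M[\lambda]=\mathcal S^2(\pi)^\vee$.

Let $\xi\in E'$ with $|\xi|<1$. The completion of $\tilde P\otimes_{\lambda\mapsto\xi}\mathcal O_{E'}$ is the unit ball of a Banach representation $\Pi_\xi$ whose reduction is a scalar extension of $\pi$. So $\Pi_\xi$ is admissible, absolutely irreducible and non-ordinary. It contains locally algebraic vectors of type $\mathrm{Sym}^r$, so its infinitesimal character does not depend on $\xi$.

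Taking $Q=\mathcal O_{E'}$ shows that $M\otimes_{R,\xi}E'$ is dual to $\check{\mathcal S}^1(\Pi_\xi)$. By (Q5) and [ST, Thm. 7.1], Proposition 4.1 applies to $M$. So there is $j_0$ such that
$$\mathfrak m^{j_0+i}\bar M\subset t^i\bar M\qquad\text{for all }i\ge0.\tag{9}$$

It follows that $\bar M$ is finite over $k[[\lambda,t]]$. So $\mathcal S^1(\pi)^\vee$ and $\mathcal S^2(\pi)^\vee$ are finite over $k[[T]]$. Since $\mathbb D^1\pi$ is supersingular, Lemma 2.1 gives (a). In particular $\bar M[\lambda]=0$, so $\bar M$ has rank $\mu_0$ over $k[[\lambda,t]]$.

For (b), choose an open normal subgroup $U'\subset U$ contained in $1+\mathfrak m^{j_0+p^n}$. Put $K=T_nU'(1+p\mathbb Z_p)$. By (9), $\mathcal S^1(\pi_j)^K$ is dual to $\bar M/(\lambda^j,t^{p^n})\bar M$. The dimension of this space is at least the rank of $\bar M$ over $k[[\lambda^j,t^{p^n}]]$, which is $jp^n\mu_0$. ∎

The point of (b) is that $K$ does not depend on $j$.

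### The family on the split side

Let $\hat P=\varprojlim\pi_j$, and let $V_A\subset\hat P$ be the $A$-module of smooth vectors. It contains $P$ and is $\lambda$-saturated in $\hat P$. So $V_A$ is torsion-free and $V_A/\lambda^j=\pi_j$.

**Lemma 6.2.** *The module $V_A$ is cofinite.*

*Proof.* The compact module $N=\mathrm{Hom}_A(\hat P,A)$ is $A$-flat, and $N/\lambda=\pi^\vee$. So it has a resolution $N_\bullet$ by finite free $A[[G_0]]$-modules. Let $\mathfrak a$ be the kernel of $A[[G_0]]\to A[\mathrm{GL}_2(\mathbb F_p)]$, and put
$$\mathcal C^\bullet=\varinjlim_j\mathrm{Hom}_A(N_\bullet/\mathfrak a^jN_\bullet,A).$$
Its terms are finite sums of copies of $C^\infty(G_0,A)$, and $H^0(\mathcal C^\bullet)=V_A$. We show that its higher cohomology vanishes.

The $\mathfrak a$-adic filtration is complete with noetherian graded ring, so the Artin–Rees lemma holds. Since $k((\lambda))$ is an injective $A$-module, $\mathcal C^\bullet[1/\lambda]$ is exact in positive degrees. Thus $H^i(\mathcal C^\bullet)$ is $\lambda$-power torsion for $i>0$.

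On the other hand, $\mathcal C^\bullet/\lambda$ is a resolution of $\pi$, and $V_A\to\pi$ is surjective. The long exact sequence gives $H^i(\mathcal C^\bullet)[\lambda]=0$ for $i>0$. So these groups vanish. ∎

**Lemma 6.3.** *The representation $V_F=V_A\otimes_AF$ has finite length, and contains the irreducible principal series $P_F=P\otimes_{k[\lambda]}F$. It has at most two infinite-dimensional constituents, and none is supersingular.*

*Proof.* By (Q2), $P_F$ is a principal series with transcendental parameter, so it is irreducible. Its map to $V_F$ is nonzero, hence injective.

Let $\mathfrak n$ be the augmentation ideal of the Iwasawa algebra of $I_1/(1+p\mathbb Z_p)$. The $\mathfrak n$-adic graded ring is again a Heisenberg enveloping algebra [BHHMS, §5.3]. So
$$e(V)=\lim_{j\to\infty}\frac{\dim V[\mathfrak n^j]}{j}$$
is additive on admissible representations of at most linear growth. It vanishes only on finite-dimensional ones.

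A summand as in (Q3a) has $\dim V[\mathfrak n^j]=j$, and a principal series is a sum of two such summands. So $e=2$ for principal series and twists of Steinberg, and $e=4$ for supersingular representations.

The submodule $\hat P[\mathfrak n^j]$ is closed and saturated in $\hat P$. So it is free over $A$, of rank at most $\dim\pi[\mathfrak n^j]$. Hence $V_F$ is admissible with $e(V_F)\le4$, and $Q=V_F/P_F$ has $e(Q)\le2$.

The space $Q^{\mathrm{SL}_2}$ is finite-dimensional. Since $\mathrm{SL}_2$ is perfect, $Q/Q^{\mathrm{SL}_2}$ has no nonzero finite-dimensional subrepresentation. If it is nonzero, it therefore contains an infinite-dimensional irreducible subrepresentation. That subrepresentation must have $e=2$, and the remaining quotient has $e=0$. ∎

### Comparing the fibres

**Proposition 6.4.** *We have $0<\mu_0\le8$.*

*Proof.* *Upper bound.* Fix $n$ and take $K$ as in Lemma 6.1(b). By (6), $H^1(\mathcal X_C,\pi_j)=\mathcal S^1(\pi_j)^K$. So (7) gives
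$$[L:\mathbb Q_p]\,j\,p^n\mu_0\le\dim_kH^2(\mathcal X_L,\pi_j).$$
By Lemma 6.2 and Proposition 5.2, the $A$-modules $H^2(\mathcal X_L,V_A)$ and $H^3(\mathcal X_L,V_A)$ are finitely generated. So the right side is $j\dim_FH^2(\mathcal X_L,V_F)+O(1)$ as $j\to\infty$. Divide by $j$ and let $j\to\infty$. With Corollary 5.3, this gives
$$[L:\mathbb Q_p]\,p^n\mu_0\le\dim_FH^2(\mathcal X_L,V_F)\le\sum_V\dim H^2(\mathcal X_L,V^{\rm sp}),$$
where $V$ runs over the constituents of $V_F$, with multiplicity.

Now let $[L:\mathbb Q_p]\to\infty$. By (7) and (6),
$$p^n\mu_0\le\sum_V\dim H^1(\mathcal X_C,V^{\rm sp})\le\sum_V\Big(\dim\mathcal S^1(V^{\rm sp})^{T_n}+\dim H^1(K,\mathcal S^0V^{\rm sp})\Big).$$
The group $K$ is $p$-valued of dimension four, so it has four topological generators. The last term in each summand is therefore at most $4$. The finite list of the $V^{\rm sp}$ does not depend on $n$. By Lemma 6.3 and Corollary 5.3, we get $p^n\mu_0\le8p^n+O(1)$. Hence $\mu_0\le8$.

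*Nonvanishing.* Suppose $\mu_0=0$. By Lemma 6.1(a), all $\mathcal S^i(\pi)$ vanish. So $H^*(\mathcal X_L,\pi)=0$ for all $K$ and $L$. By finite generation and Nakayama's lemma, $H^*(\mathcal X_L,V_A)=0$. With $Q=V_F/P_F$, we obtain
$$H^2(\mathcal X_L,P_F)\cong H^1(\mathcal X_L,Q).\tag{10}$$

Fix $j>\mathrm{length}(Q)$. Take $K=U'(1+p\mathbb Z_p)$, where $U'\subset U$ is open and contained in $1+\mathfrak m^j$. By Corollary 5.3 and (7), the right side of (10) has dimension at most $[L:\mathbb Q_p]\,\mathrm{length}(Q)+O(1)$ as $L$ grows.

Put $\mathcal I=P[1/\lambda]$. By (8), the left side of (10) has the same dimension as $H^2(\mathcal X_L,\mathcal I(y_0))$ for some closed point $y_0$ with $\mathcal I(y_0)$ irreducible. By Proposition 3.1, $\mathcal S^1(\mathcal I(y_0))$ is infinite-dimensional. So its $\mathfrak m^j$-torsion, which is fixed by $K$, has dimension at least $j$. By (6) and (7), the left side of (10) has dimension at least $[L:\mathbb Q_p]\,j$. For large $L$ this is a contradiction. ∎

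## 7. Proofs of Theorems C and A and Corollary D

Propositions 3.1 and 6.4 and Lemmas 3.2 and 6.1 cover all absolutely irreducible representations, up to twist and finite-dimensional pieces. So on representations of finite length with a central character:

- $\mathcal S^0$ and $\mathcal S^2$ are finite-dimensional;
- $(\mathcal S^1)^\vee$ is finite over $k[[T]]$;
- $\mathrm{rk}_T\mathcal S^1$ is additive.

Let $\Pi$ be an admissible unitary Banach representation with a central character. Let $\Theta$ be an invariant lattice whose reduction $\bar\Theta$ has finite length. Put $M^i=\mathcal S^i(\Pi/\Theta)^\vee$, so that $\check{\mathcal S}^i(\Pi)'=M^i[1/p]$. There are exact sequences
$$0\to M^i/\varpi\to\mathcal S^i(\bar\Theta)^\vee\to M^{i-1}[\varpi]\to0.\tag{11}$$
Hence $M^0$ and $M^2$ are finite over $\mathcal O$, and $M^1[\varpi]$ is finite. If $\check{\mathcal S}^1(\Pi)$ is quasi-simple, then (5) gives
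$$\mu(\check{\mathcal S}^1(\Pi))=\mathrm{rk}_T\mathcal S^1(\bar\Theta).\tag{12}$$

**Proof of Theorem C.** It remains to show that $\mu_0=8$. The representation $\Pi_0$ from the proof of Lemma 6.1 is of the form $\Pi(\rho_0)$. By (1), (Q5) and (12), $\mu_0=2\mu(\mathrm{JL}(\rho_0))$. This number is positive by Proposition 6.4, so it is at least $8$ by (Q6a). Proposition 6.4 gives the reverse inequality. ∎

**Lemma 7.1.** *For every absolutely irreducible $\rho$, the representation $\mathrm{JL}(\rho)$ has no nonzero finite-dimensional quotient.*

*Proof.* We may enlarge $E$. Let $\Theta\subset\Pi(\rho)$ be an invariant lattice. Since $\omega^2\ne1$, (Q3b) shows that $\bar\Theta$ has at most one finite-dimensional constituent, and that it is a character.

We first improve the lattice. The $\mathcal O$-module $Q=\varprojlim(\Theta/\varpi^j)_{\mathrm{SL}_2}$ is cyclic. It is finite, since otherwise $\Pi(\rho)$ would have a one-dimensional quotient. Because $\mathrm{SL}_2$ is perfect, the kernel of $\Theta\to Q$ is a lattice whose reduction has no $\mathrm{SL}_2$-coinvariants. Replace $\Theta$ by this kernel. Then $\mathbb D^0\bar\Theta=0$.

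The map $V\mapsto[\mathbb D^1V]-[\mathbb D^0V]$ to the Grothendieck group is additive. By (Q3b) and (Q4), $\mathbb D^1\bar\Theta$ is therefore either supersingular, or has the constituents of
$$\mathrm{Ind}(\chi_1^{-1}\omega\otimes\chi_2^{-1})\oplus\mathrm{Ind}(\chi_2^{-1}\omega\otimes\chi_1^{-1}).$$
At most one of these two summands is reducible. So $\dim(\mathbb D^1\bar\Theta)^{\mathrm{SL}_2}\le1$. By Lemma 2.1,
$$\mathcal S^2(\bar\Theta)=0,\qquad\dim\mathbb D^0\mathcal S^1(\bar\Theta)\le1 .$$

By (11), $M^1$ is torsion-free and $M^1/\varpi$ embeds in $\mathcal S^1(\bar\Theta)^\vee$. Let $W\subset M^1[1/p]$ be a finite-dimensional $D^\times$-submodule. Then $(W\cap M^1)/\varpi$ embeds in $\mathbb D^0\mathcal S^1(\bar\Theta)$, so $\dim W\le1$.

But $M^1[1/p]\cong(\mathrm{JL}(\rho)')^{\oplus2}$ by (1). A nonzero finite-dimensional submodule of $\mathrm{JL}(\rho)'$ would give such a $W$ of dimension at least two. ∎

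**Proof of Theorem A.** By (Q5), $\mathrm{JL}(\rho)$ is quasi-simple. By (Q3b), the reduction of $\Pi(\rho)$ has $d=2$. So Theorem C, (12) and (1) give
$$\mu(\mathcal T(\rho))=\mu(\mathrm{JL}(\rho))=4 .$$
In particular $\mathcal T(\rho)$ is infinite-dimensional. It has no nonzero finite-dimensional quotient, by Lemma 7.1. It has no nonzero finite-dimensional subrepresentation, since $\mathrm{JL}(\rho)^{1\text{-alg}}$ is the largest finite-dimensional subrepresentation of $\mathrm{JL}(\rho)$.

So (Q6b) applies, over $E$ and over every finite extension of $E$. This proves that $\mathcal T(\rho)^{\rm an}$ is absolutely irreducible. The statement for $\mathcal T(\rho)$ follows, because passage to analytic vectors is exact and faithful [ST, Thm. 7.1]. ∎

**Proof of Corollary D.** The $\check{\mathcal S}^i$ form a $\delta$-functor, and $\check{\mathcal S}^0$ and $\check{\mathcal S}^2$ are finite-dimensional by (11). So we may assume that $\Pi$ is absolutely irreducible and infinite-dimensional. The non-ordinary case follows from Theorem A and (1).

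If $\Pi$ is ordinary, then $d(\bar\Theta)=1$. Scholze's functor preserves infinitesimal characters in general [DR], so $X=\check{\mathcal S}^1(\Pi)$ is quasi-simple. Quasi-simple representations have finite length [Di]. By Theorem C and (12), $\mu(X)=4$. By (Q6a), $X$ has exactly one infinite-dimensional constituent, and (Q6b) applies to it. ∎

## 8. Proof of Theorem B

Put $V=\mathcal T(\rho)^{\rm an}$. We enlarge $E$ when needed.

Clifford theory applies to admissible locally analytic representations. Indeed, closed subrepresentations form a modular lattice. If a finite group acts on a modular lattice and the fixed sublattice satisfies both chain conditions, then so does the whole lattice [Fi]. So the restriction of an irreducible representation to a normal subgroup of finite index has finite length, and is therefore semisimple.

We also use Schur's lemma [DS]: the endomorphism algebra of an irreducible admissible representation is finite-dimensional, and it equals $E$ exactly when the representation is absolutely irreducible.

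Since $\mathbb Q_p^\times U$ is normal of finite index in $D^\times$, we get $V|_U=V_1\oplus\dots\oplus V_\ell$. The $V_i$ are absolutely irreducible, and they are conjugate under $D^\times$ up to isomorphism.

*Step 1: $\ell$ divides $4$.* Let $\mathcal D$ be the completion of $E[[U]]$ for the degree function of §4, with $\nu\geq p$ large. Conjugation by $D^\times$ preserves $\mathcal D$. Put
$$N=\mathcal D\otimes_{D(U,E)}V'=\mathcal D\otimes_{E[[U]]}\mathcal T(\rho)',\qquad N_i=\mathcal D\otimes_{D(U,E)}V_i'.$$
Let $M\subset\mathcal T(\rho)'$ be an invariant lattice. Step 1 in the proof of Proposition 4.1, without the variable $\lambda$, gives $\mathrm{gr}\,N=(\mathrm{gr}_{\mathfrak m}\bar M)[\epsilon^{\pm1}]$. This module is killed by a power of $J$. For every ramified line $T$, it is finite of rank $4$ over $k[\bar t,\epsilon^{\pm1}]$.

The closure $\mathcal D_T$ of $E[T]$ in $\mathcal D$ is the ring of functions on a closed disc, with graded ring $k[\bar t,\epsilon^{\pm1}]$. So $N$ is finite of rank $4$ over $\mathcal D_T$. Note that a finite $\mathcal D_T$-module has positive rank exactly when it is infinite-dimensional over $E$.

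The $\mathcal D_T$-rank of $N_i$ is the sum of the multiplicities of $\mathrm{gr}\,N_i$ along the two components of $V(J)$. So it does not depend on $T$. By conjugation, it does not depend on $i$ either. It therefore equals $4/\ell$.

*Step 2: $V_i\not\cong V_i\otimes\psi$ for every character $\psi$ of $U$ of order $p$.* Suppose otherwise. Then $V_i'$ has an automorphism $\phi$ with $\phi g=\psi(g)g\phi$ for $g\in U$, after possibly inverting $\psi$. By Schur's lemma we may assume $\phi^p=1$.

Since $\deg(\psi(g)-1)\geq\nu/(p-1)>1$, the map $g\mapsto\psi(g)g$ extends to an isometric automorphism of $\mathcal D$. So $\phi$ extends to $N_i$. Its $p$ eigenspaces are permuted transitively by $U$, so all of them are infinite-dimensional.

The subgroup $U\cap(1+p\mathcal O_D)$ has index $p^2$ in $U$. Hence $\ker\psi$ contains a ramified line $T$. The eigenspaces of $\phi$ are then $\mathcal D_T$-submodules, each of positive rank. This gives $p\le4$, a contradiction.

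*Step 3: open subgroups.* It suffices to treat an open normal subgroup $U'\subset U$. After extending $E$, the algebra $\mathcal E=\mathrm{End}_{U'}(V_i)$ is split semisimple. The finite $p$-group $H=U/U'$ acts on it, and $\mathcal E^H=E$. Suppose $\mathcal E\ne E$. We show that $\mathcal E$ contains a character of $H$ of order $p$, contradicting Step 2.

If $\mathcal E$ has several simple factors, then $H$ permutes them transitively. A stabilizer lies in a normal subgroup of index $p$. So the centre of $\mathcal E$ contains such a character.

Otherwise $\mathcal E=\mathrm{End}(W)$, where $W$ is an irreducible projective representation of $H$ of dimension greater than one. After extending $E$, it lifts to a central extension of $H$ that is a finite $p$-group. Finite $p$-groups are monomial, so $W$ is induced from a subgroup of index $p$. This subgroup contains the centre, since $W$ is irreducible. Thus $W\cong W\otimes\psi$ for a character $\psi$ of $H$ of order $p$.

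So $\mathcal E=E$, and $V_i|_{U'}$ is absolutely irreducible.

*Step 4: the criterion for $\ell=1$.* An isomorphism $V\cong V\otimes(\eta\circ\mathrm{Nrd})$ is a non-scalar $U$-endomorphism of $V$. So it forces $\ell>1$.

Conversely, suppose $\ell>1$, and put $\mathcal E=\mathrm{End}_U(V)$. The group $\Delta=D^\times/\mathbb Q_p^\times U$ is dihedral of order $2(p+1)$. Its nontrivial characters are the three $\eta\circ\mathrm{Nrd}$, and $\mathcal E^\Delta=E$. Let $\Delta_0\subset\Delta$ be the cyclic subgroup of order $p+1$.

If $\mathcal E^{\Delta_0}\ne E$, then it contains the nontrivial character of $\Delta/\Delta_0$.

Otherwise $\Delta_0$ permutes the simple factors of $\mathcal E$ transitively, and the cyclic stabilizer of a factor fixes only the scalars in it. An automorphism of a matrix algebra is inner, so each factor is $E$. Thus $\mathcal E=E^\ell$ is a transitive permutation representation of $\Delta_0$. As $\ell$ is even, it contains the quadratic character of $\Delta_0$ exactly once. That line is $\Delta$-stable.

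In both cases $\mathcal E$ contains some $\eta\circ\mathrm{Nrd}$. By irreducibility, $V\cong V\otimes(\eta\circ\mathrm{Nrd})$. ∎

## References

- [AW] K. Ardakov, S. Wadsley, *On irreducible representations of compact $p$-adic analytic groups*, Ann. of Math. 178 (2013).
- [BHHMS] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Gelfand–Kirillov dimension and mod $p$ cohomology for $\mathrm{GL}_2$*, Invent. Math. 234 (2023).
- [BK] S. Bloch, K. Kato, *$p$-adic étale cohomology*, Publ. Math. IHÉS 63 (1986).
- [BL] L. Barthel, R. Livné, *Irreducible modular representations of $\mathrm{GL}_2$ of a local field*, Duke Math. J. 75 (1994).
- [Br] C. Breuil, *Sur quelques représentations modulaires et $p$-adiques de $\mathrm{GL}_2(\mathbb Q_p)$*, I, Compositio Math. 138 (2003); II, J. Inst. Math. Jussieu 2 (2003).
- [CDN] P. Colmez, G. Dospinescu, W. Nizioł, *Factorisation de la cohomologie étale $p$-adique de la tour de Drinfeld*, arXiv:2204.11214.
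- [Di] P. Ding, *Finite length of locally analytic vectors for $\mathrm{GL}_2(F)$ and $D_F^\times$*, arXiv:2610.15841.
- [DPS] G. Dospinescu, V. Paškūnas, B. Schraen, *Gelfand–Kirillov dimension and the $p$-adic Jacquet–Langlands correspondence*, arXiv:2201.12922.
- [DR] G. Dospinescu, J. E. Rodríguez Camargo, *A Jacquet–Langlands functor for $p$-adic locally analytic representations*, arXiv:2411.17082.
- [DS] G. Dospinescu, B. Schraen, *Endomorphism algebras of admissible $p$-adic representations of $p$-adic Lie groups*, Represent. Theory 17 (2013).
- [Fi] J. W. Fisher, *Chain conditions for modular lattices with finite group actions*, Canad. J. Math. 31 (1979).
- [HM] D. Hansen, L. Mann, *$p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet–Langlands correspondence*, arXiv:2207.04073.
- [HW1] Y. Hu, H. Wang, *On some mod $p$ representations of quaternion algebra over $\mathbb Q_p$*, arXiv:2201.01464.
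- [HW2] Y. Hu, H. Wang, *On some $p$-adic and mod $p$ representations of quaternion algebra over $\mathbb Q_p$*, arXiv:2301.06053.
- [Hy] O. Hyodo, *A note on $p$-adic étale cohomology in the semi-stable reduction case*, Invent. Math. 91 (1988).
- [JL] C. Johansson, J. Ludwig, *A quotient of the Lubin–Tate tower II*, with an appendix by D. Hansen, Math. Ann. 380 (2021).
- [Ko] J. Kohlhaase, *Smooth duality in natural characteristic*, Adv. Math. 317 (2017).
- [Lu] J. Ludwig, *A quotient of the Lubin–Tate tower*, Forum Math. Sigma 5 (2017).
- [LW] H. Liu, H. Wang, *On the finite length of some $p$-adic representations of the quaternion algebra over $\mathbb Q_p$*, arXiv:2510.19218.
- [P1] V. Paškūnas, *Extensions for supersingular representations of $\mathrm{GL}_2(\mathbb Q_p)$*, Astérisque 331 (2010).
- [P2] V. Paškūnas, *The image of Colmez's Montreal functor*, Publ. Math. IHÉS 118 (2013).
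- [RZ] M. Rapoport, Th. Zink, *Period spaces for $p$-divisible groups*, Ann. of Math. Studies 141 (1996).
- [Sch] P. Scholze, *On the $p$-adic cohomology of the Lubin–Tate tower*, Ann. Sci. ÉNS 51 (2018).
- [So] R. Sorgdrager, *Gelfand–Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units*, arXiv:2602.08856.
- [ST] P. Schneider, J. Teitelbaum, *Algebras of $p$-adic distributions and admissible representations*, Invent. Math. 153 (2003).
- [SW] P. Scholze, J. Weinstein, *Moduli of $p$-divisible groups*, Camb. J. Math. 1 (2013).
- [We] J. Weinstein, *$\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$ as a geometric fundamental group*, IMRN (2017).
- [X] Y. Xiao, *On the irreducibility of locally analytic vectors in certain Banach representations of $D^\times$*, arXiv:2611.04514.
- [Zh] J. Zhao, *Ramified tori and Gelfand–Kirillov dimension of mod $p$ representations*, with an appendix by Y. Hu, arXiv:2611.04350.
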